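\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem*{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Nm}{Nm}
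\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\disc}{disc}

\begin{document}
\title{Hermitian cubes over quadratic rings and an application to $6$-Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ho and Satriano attached Hermitian representations to algebras of any degree. We count orbits in such a representation as the algebra varies, in the case of $3\times3\times3$ arrays over quadratic rings. As an application, we prove that when all elliptic curves over $\Q$ are ordered by height, the average size of the $6$-Selmer group is at most $12$, the conjectured value.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about the ranks of elliptic curves comes from counting orbits of representations. In this way Bhargava and Shankar \cite{BS2,BS3,BS4,BS5} proved that for $n=2,3,4,5$, the average size of the $n$-Selmer group of elliptic curves over $\Q$ is the sum of the divisors of $n$. The same formula is conjectured for all $n$ \cite{BS4,PR}, and Landesman \cite{Lan} proved its analogue over $\mathbb F_q(t)$ in the large $q$ limit. Over $\Q$, Bhargava, Shankar, and Swaminathan \cite{BSS} showed that the second moment of $|\Sel_2|$ is at most $15$. For $n>5$ no representation is available to parametrize Selmer elements, and we know of no finite bound for the average in the literature.

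In this paper, we prove the conjectured upper bound for $n=6$. The average is over all curves, with no exceptional set removed.

\begin{introtheorem}[$6$-Selmer groups]
When all elliptic curves $E/\Q$ are ordered by height, the limit superior of the average of $|\Sel_6(E)|$ is at most $12$.
\end{introtheorem}

Hence $6^{\operatorname{rank}E(\Q)}$ and the size of the $6$-torsion of the Tate--Shafarevich group each have average at most $12$. By H\"older's inequality and \cite[Theorem 1.1]{AH}, the $s$-th moment of the number of integral points on $E$ is bounded for all $s<\log_26$. Alp\"oge and Ho proved this for $s\le\log_25$. We do not prove the matching lower bound of $12$.

We now describe the connection with Hermitian representations. Ho and Satriano \cite{HS} construct a representation $\mathcal H_{A,m}$ from an algebra $A$ and an integer $m$, and propose it as a uniform source of moduli problems. Our starting point is to let $A$ depend on the object being counted. An element of $\Sel_6(E)$ is a pair $(\eta,\xi)\in\Sel_2(E)\times\Sel_3(E)$. Represent $\eta$ by a binary quartic form with leading coefficient $a$. In Section \ref{sec:cubes}, we show that $\xi$ gives a point of an integral model of $\mathcal H_{A,3}$ for $A=\Q\times\Q(\sqrt a)$, that is, a triple of vectors in a lattice of rank $9$.

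A typical such lattice has only $O(1)$ points in the relevant region, so the usual geometry of numbers does not apply. However, the lattices equidistribute as $|a|\to\infty$, by a theorem of Einsiedler, Margulis, Mohammadi, and Venkatesh \cite{EMMV}. As in \cite{EMM}, the main difficulty is then that a few lattices with very short vectors could carry most of the triples. We rule this out in Sections \ref{sec:pencils} and \ref{sec:count} by counting \emph{pairs} of vectors in each lattice and in its dual. The cases where this fails come from rational points of small height, and they are treated in Section \ref{sec:exc}. We compute the main term in Section \ref{sec:main}.

Several ideas are borrowed. Fibering over the leading coefficient of a quartic comes from \cite{BSS}, the closest earlier work. The geometry of cubes over a fixed algebra is due to Bhargava and Ho \cite{BH1}. Proving integrality by deforming over a surface follows Romano and Thorne \cite{RT}. Homogeneous dynamics was applied to other Selmer averages in \cite{SSS}. Our use of sphere packing follows Helfgott and Venkatesh \cite{HV}, and the link between small points and skewed lattices appears in work of Laga and Thorne \cite{LT}.

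\medskip\noindent\textbf{Notation.} Write $E\colon y^2=x^3+Ix+J$ with $I,J\in\Z$, where no prime has both $p^4\mid I$ and $p^6\mid J$. Its discriminant is $\Delta$ and its height is $\max(4|I|^3,27J^2)$. Sums over $E$ run over the set $\cE(Y)$ of curves with height in $[Y^{12},(2Y)^{12})$, so that $|\cE(Y)|\asymp Y^{10}$. The letter $C$ denotes a constant that may change from line to line. We write $u^\#$ for the adjugate of a matrix, $y^+=\max(y,0)$, and $[G]=G(\Q)\backslash G(\A)$ with its Tamagawa measure. The Kummer map is $\partial_n$, and $\hat h\sim\frac12h(x)$.

\section{Hermitian cubes over quadratic rings}\label{sec:cubes}

In this section, we attach cubes to Selmer elements and study the resulting lattices.

\subsection{Definitions}
Let $\alpha$ be a nonzero integer, $O=\Z[\delta]/(\delta^2-\alpha)$, and $K=O\otimes\Q$. The same definitions apply over other base rings. The spaces of skew-Hermitian and Hermitian $3\times3$ matrices over $O$ are
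\[
W=\{N+\delta B\},\qquad W'=\{B+\delta N\},
\]
where $B$ is symmetric and $N$ is the alternating matrix of $v\mapsto n\times v$. The pairing $\operatorname{tr}(uM)/\delta$ between $W'$ and $W$ is perfect away from $2$. Put $\Det=\det$ on $W'$, and on $W$ put
\[
\Det(N+\delta B)=\det(N+\delta B)/\delta=n^TBn+\alpha\det B .
\]
A \emph{cube} is an element $M(x)=x_1M_1+x_2M_2+x_3M_3$ of $W^3$. Over $\Q$, this is the space $\mathcal H_{\Q\times K,3}$ of \cite{HS}. A cube has a ternary cubic form $g_M=\Det M(x)$. We write $b(M)$ for the determinant of the linear map $x\mapsto n(x)$.

The group $\mathbf G=\{(\gamma_1,\gamma)\in\GL_3\times\Res_O\GL_3:\det\gamma_1\cdot\Nm\det\gamma=1\}$ acts by $M\mapsto\gamma M(x\gamma_1)\gamma^*$, and it preserves $b(M)$ modulo $\alpha$. It acts through the semisimple group $G=\mathbf G/\Res_O\mathbb G_m$. The fundamental group of $G$ is $\Res_K\mu_3$, so $\tau(G)=3$ when $K$ is a field. Let $H$ be the kernel of $G\to\PGL_3$. It acts on $W$ and $W'$, preserving $\Det$. The map $G\to\PGL_3$ is surjective on points over fields and over $\Z_p$, so
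\begin{equation}\label{eq:approx}
G(\A)=G(\Q)H(\A)G(\hat\Z)\SL_3(\R).
\end{equation}
For the integral gauge forms, $G(\Z_p)$ and $H(\Z_p)$ have volumes $\gg1$ and $1+O(p^{-2})$, uniformly in $\alpha$.

\subsection{The cube of a binary quartic}
Let $f=(a,b,c,d,e)$ be a separable binary quartic with $\alpha=4a\ne0$. Define the cube $M_f$ by
\[
n=(x,y,bz),\qquad B=\begin{pmatrix}x+cz&0&dz/2\\0&-z&0\\dz/2&0&ez\end{pmatrix}.
\]
Then $b(M_f)=b$ and
\[
g_{M_f}=x^3+cx^2z+(bd-4ae)xz^2+(b^2e+ad^2-4ace)z^3-y^2z ,
\]
which defines the Jacobian $E_f$ of $z^2=f$. The $2$-covering map sends the points at infinity to $\pm P\in E_f(K)$, where $x(P)=b^2/\alpha-c$. The class of $f$ in $H^1(\Q,E_f[2])$ is $\sigma\mapsto\sigma P'-\chi(\sigma)P'$, where $2P'=P$ and $\chi$ is the character of $K$.

We will use the following scaling. For $S,Y>0$, let
\begin{equation}\label{eq:scale}
f'=(a/S^2,\ b/SY,\ c/Y^2,\ dS/Y^3,\ eS^2/Y^4),\qquad \mu=(SY)^{1/3}.
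\end{equation}
If $M_{f'}$ has parts $N',B'$, then $M_f$ is carried to the cube with parts $\mu N',\ \mu B'/S$ by
\[
\gamma_1=\operatorname{diag}(Y^{1/3},Y^{4/3},Y^{-5/3}),\qquad\gamma=\mu^{-1}\operatorname{diag}(Y^{1/3},Y^{4/3},SY^{-2/3}).
\]

If the curve $g_M=0$ is smooth, then $M(x)$ has rank $2$ on it. Let $\cA$ be its hyperplane class. Let $\cN$ be the class of the map $k$ that sends $x$ to the kernel of $M(x)$.

\begin{lemma}\label{l:orbits}
Over a field of characteristic zero, the following hold.
\begin{enumerate}
\item For $M_f$ we have $\cN-\cA=P$, after choosing the sign of $P$. The stabilizer of $M_f$ in $G$ is $E_f[3]$.
\item Let $\xi\in H^1(E_f[3])$ be soluble, or locally soluble if the field is $\Q$. Twisting by $\xi$ gives a rational cube $M_{f,\xi}$ whose cubic is the covering $\xi$. For fixed $a$, its orbit determines and is determined by $\xi$ and the class of $f$ modulo translations $x\mapsto x+ty$.
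\item For fixed $a$ and $b$, the map $(g,c,d,e)\mapsto gM_f$ has Jacobian $j\alpha$, where $j\in\Q^\times$ is an absolute constant.
\end{enumerate}
\end{lemma}
\begin{proof}
The upper left $2\times2$ minor of $M_f$ is $-\alpha z(x-x(P)z)$, with divisor $4(0)+(P)+(-P)$. This is the sum of a divisor in $|\cN|$ and its conjugate, so $\cN=2(0)+(\pm P)$. A determinantal representation of a smooth cubic is determined by $\cN$ and has only scalar automorphisms \cite{Be}. The determinant condition in $\mathbf G$ says that the invariant differential is preserved. So the stabilizer consists of the translations fixing $\cA$ and $\cN$, which proves (1).

Since $H^1(\mathbf G)$ is trivial, the only obstruction in (2) is the Brauer class over $K$ of the twisted target plane of $k$. The covering maps to that plane, so the class vanishes. Since $(a,E_f,P)$ is equivalent to $f$ modulo translation, (2) follows.

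The Jacobian in (3) is a polynomial in $a,\dots,e$, and it is nonzero by (1) and (2). Under \eqref{eq:scale}, the forms $dM$, $dg$, and $dc\,dd\,de$ have weights $Y^9S^{-9}$, $S^{-8}$, and $Y^9S^{-3}$. So the Jacobian has weight $S^2$, and $a$ is the only monomial of that weight.
\end{proof}

\subsection{Key property: integrality}

\begin{proposition}\label{p:int}
Let $p\ge5$, and let $f$ be a $\Q_p$-soluble quartic over $\Z_p$ with $p^2\nmid a$ or $p\nmid b$. If $\xi=\partial_3(P_0)$ with $P_0\in E_f(\Q_p)$, then the orbit of $M_{f,\xi}$ contains an integral cube $M$ with $b(M)\equiv b\pmod\alpha$.
\end{proposition}
\begin{proof}
We may assume that $P_0=(x,y)$ is integral with $y\neq0$, since otherwise $\xi=0$. The equation of $E_f$ says that
\[
\det\begin{pmatrix}2a&b&x\\b&2(x+c)&-d\\x&-d&2e\end{pmatrix}=-2y^2 .
\]
The corresponding quadratic form takes the value $f(s,t)$ at $(s^2,st,-t^2)$. So it represents a nonzero square, and the orthogonal complement is hyperbolic. The matrix is therefore the Gram matrix of vectors $v_1,v_2,v_3$ in a unimodular lattice of determinant $-2$. Conversely, any three vectors in that lattice give a quartic and a point on its Jacobian.

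As a polynomial in the $v_i$, the product $a\disc f$ is squarefree and nonzero modulo $p$, since the Gram map is smooth where $y\ne0$. By Bertini's theorem, we can deform the $v_i$ to polynomials $v_i(t)$ with $v_1'(0)=v_2$ so that $a\disc f$ is squarefree in $\cO=\Z_p[[t]]$. Since $a'(0)=b$, we have $a(t)\notin(p,t)^2$. Thus $\cO[\delta]$ is regular.

Consider the strict henselization of $\cO$ at a prime of height one. There $E_f$ is a regular model, so the deformed point $P_0$ is divisible by $3$, and rational $3$-torsion points act through integral matrices $\gamma_1$. The reduction of $M_f$ is a stable Kronecker module: either its determinant is irreducible, or it is the generic alternating matrix. A nonzero map between stable modules of the same dimensions is invertible. Hence the accompanying matrices $\gamma$ are integral up to scalars.

It follows that the standard pair of lattices, taken up to scalars, is invariant under the twisted Galois action. The scalings form a permutation lattice, which has trivial $H^1$, so some such pair descends. Doing this at all primes of height one gives reflexive modules over $\cO$ and $\cO[\delta]$ on which the twisted cube is integral. They are free, because both rings are regular, semilocal, and of dimension two. The congruence holds at the prime $(\alpha)$ if $\alpha$ is not a unit. Now set $t=0$.
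\end{proof}

\subsection{Admissible cubes}
Let $S\ll Y$ be a power of $2$ with $S\ge1$, and put $R=Y/S$. An integral locally soluble quartic $f$ is \emph{$S$-reduced} for $E$ if $a\ne0$, the form $f'$ in \eqref{eq:scale} is bounded, and $E_f$ is a rescaling of $E$ by a factor of bounded height. Every nonzero $\eta\in\Sel_2(E)$ has an $S$-reduced representative for some $S$ \cite[\S\S2--3]{BS2}. A quartic at height $t$ in the Siegel set has $S\asymp Y/t^2$.

For $|\alpha|\ll S^2$, give $W(\R)$ and $W'(\R)$ the norms
\[
\|N+\delta B\|=S^{-2/3}\max(|N|,S|B|),\qquad\|B+\delta N\|=S^{-1/3}\max(|B|,S|N|).
\]
Each $h\in H(\A)$ defines lattices $L_h\subset W(\R)$ and $L_h'\subset W'(\R)$ of covolume $\asymp1$. They consist of the $h_\infty^{-1}v$, where $v$ is rational and every $h_p^{-1}v$ is integral. On both lattices $\Det$ is integral, and its polarization is $\ll S\|u\|\|u'\|\|u''\|$. For $u,u'\in L_h'$ we have
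\begin{equation}\label{eq:jordan}
u'u^\#u'\in L_h',\qquad \|u'u^\#u'\|\ll S\|u\|^2\|u'\|^2 .
\end{equation}

\begin{definition}\label{d:adm}
Fix a finite set of places $\Sigma\ni2,3,\infty$. An \emph{admissible cube} is a cube $M$ in the orbit of some $M_{f,\xi}$, where $f$ is $S$-reduced and $\xi\in\Sel_3(E)$, together with $h\in H(\A)$ such that the cubes $M_v=h_v^{-1}M$ satisfy:
\begin{enumerate}
\item every $M_p$ is integral, and $\|M_\infty\|\ll R^{1/3}$ after a substitution in $\SL_3(\R)$;
\item for $p\notin\Sigma$, either $p^2\nmid\alpha$ or $p\nmid b(M_p)$;
\item for $p\in\Sigma$ we have $\max(|\alpha|_p,|b(M_p)|_p)\gg1$, and $\max(|\alpha|/S^2,|b(M_\infty)|/SY)\gg1$.
\end{enumerate}
\end{definition}

Our estimates may depend on $\Sigma$ and on the constants implied here. We take $\Sigma$ to contain the primes in the rescaling factor.

\begin{proposition}\label{p:param}
Suppose that $\eta$ has an $S$-reduced representative, and that $\xi$ lies in the subgroup $\Sel_3'(E)$ of classes trivial at $2$ and $3$, which has bounded index. Then $(\eta,\xi)$ has an admissible cube with parameter $\ll S$ and with the same algebra $K$.
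\end{proposition}
\begin{proof}
Whenever $p^2\mid a$ and $p\mid b$, replace $f$ by $f(x,py)/p^2$, which divides $S$ by $p$. Then replace $f$ by $f(x,2y)$, so that $d$ is even. The form stays reduced if we decrease $S$ until $S\asymp\max(|a|^{1/2},|b|/Y)$. Use Proposition \ref{p:int} at $p\ge5$, the cube $M_f$ at $2$ and $3$, and \eqref{eq:scale} at $\infty$. Conclude by \eqref{eq:approx}.
\end{proof}

Let $\Lambda\subset L_h$ be the saturation of the span of an admissible cube. The span has bounded index in $\Lambda$ by the minimality of $(I,J)$. Let $\Lambda^\perp\subset L_h'$ be its orthogonal complement. Choose reduced bases $v_1,v_2,v_3$ of $\Lambda$ and $u_1,\dots,u_6$ of $\Lambda^\perp$, with increasing lengths $r_i$ and $\e_k$. The invariants of $g_M$ are polynomials in the Pl\"ucker coordinates of $\Lambda$, so
\[
r_1r_2r_3\asymp\e_1\cdots\e_6\asymp R .
\]

\begin{lemma}\label{l:geom}
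Work over $\overline\Q$, and identify $W'$ with the space of $3\times3$ matrices.
\begin{enumerate}
\item The rank one matrices in $\PP(\Lambda^\perp)$ form a genus one curve $\Gamma$ of degree $6$, which meets every plane in a finite set. If $ww'^T\in\Gamma$, then $M(Q)w=0$ and $w'^TM(Q')=0$ for unique points $Q,Q'$, and $Q-Q'=P$.
\item No $3$-dimensional subspace of $\Lambda^\perp$ has a common kernel on both sides.
\item The determinant does not vanish identically on any $4$-dimensional subspace of $\Lambda^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $ww'^T\in\Gamma$ exactly when $w'^T$ kills the matrix $(M_1w,M_2w,M_3w)$. That matrix has rank at least $2$, since $g_M$ has no linear factor. So $\Gamma$ is a complete intersection in $\PP^2\times\PP^2$ parametrized by $Q$. It is cut out by quadrics and is irrational, so it lies in no plane. Choose bases with $w=w'=e_1$. The first row of $M$ is then $(0,c_1,c_2)$, and $(k_2:k_3)=(-c_2:c_1)$ on the cubic. Hence $\cN-Q=\cA-Q'$.

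In (2), a $2\times2$ block of $M$ would be a multiple of one linear form, making $g_M$ reducible. In (3), such a subspace would have a common kernel on one side or a common $2\times2$ zero block \cite{EH}. In the first case some $M(x)$ has rank at most one. In the second, $g_M$ is reducible.
\end{proof}

\begin{definition}
An admissible cube is \emph{exceptional of type $2$} if $\alpha$ is a square, \emph{of type $3$} if $\Det v_1=0$, and \emph{of type $6$} if $\Lambda^\perp$ contains a rank one vector of length at most $R^{-1/3}$.
\end{definition}

A vector of $L_h'$ outside $\Lambda^\perp$ has length $\gg1/r_3$. So if a cube is not of type $6$, then
\begin{equation}\label{eq:NR}
\|u\|r_3\gg1\quad\text{for every }u\in L_h'\text{ of rank one.}
\end{equation}

\begin{lemma}\label{l:small}
If $(\eta,\xi)$ has a cube of type $n$, then its component in $\Sel_n(E)$ is $\partial_n(P_0)$ for a point with $\hat h(P_0)\le\theta_n\log Y+O(1)$. Here $\theta_2=2$, $\theta_3=4$, and $\theta_6=19$.
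\end{lemma}
\begin{proof}
If $x(P_0)=s/t^2$, the duplication formula gives $\hat h(P_0)\le\frac12\log\max(|s|,Y^2t^2)+O(1)$. For type $2$, take $P_0=P$.

Give $\Z^3$ the unimodular metric in which $\|M_\infty\|\ll R^{1/3}$, so that $g_M$ has size $\ll Y$. The covering map of a cubic is $x=\Theta/\mathrm{Hess}^2$, where $\Theta$ and $\mathrm{Hess}$ are covariants of degrees $8,3$ and orders $6,3$ \cite{AKM}. So an integral zero $z_0$ of $g_M$ gives a point $P_0=3z_0-\cA$ with $\hat h(P_0)\le\log(Y^4|z_0|^3)+O(1)$. This settles type $3$.

For type $6$, let $u=\lambda ww^*$ be primitive, and write $u=B_u+\delta N_u$ in the frame $h_v$. Rank one gives $B_u^\#=-\alpha n_un_u^T$, and orthogonality expresses $n_u$ linearly in terms of $B_u$ when $b(M_v)\ne0$. By Definition \ref{d:adm}, the part $B_u$ is therefore primitive outside $\Sigma$, and its norm is comparable to that of $u$ at each place of $\Sigma$.

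Write $(M_1w,M_2w,M_3w)^\#=Qw^*$. The numbers $z_{ij}=\lambda\bar Q_iQ_j$ are invariant under $H$. The entries of $z_{ij}u$ are integral polynomials of degree $4$ in $M$ and degree $2$ in $u$. Taking the coefficient of $\delta$ in $(z_{ij}-\bar z_{ij})u$, we see that the bivector $((z_{ij}-\bar z_{ij})/\delta)$ has bounded denominator and has size
\begin{equation}\label{eq:line}
\ll S^2R^{4/3}\|u\|\ll Y^2 .
\end{equation}
It defines the line through $Q$ and $Q'=\bar Q$, which are distinct since $P\ne0$. Let $V\ll Y^2$ be the covolume of the corresponding rank two lattice. On this lattice $g_M=lq$, where $l$ is a primitive linear form with zero $z_0$ and $q$ is a separable integral quadratic form. Since $\|l\|=|z_0|/V$ and $\|q\|\gg1/V$, we get $|z_0|\ll YV^2\ll Y^5$. This gives the height bound, and $\xi=\partial_3(\pm P_0)$.

Finally, with $z_0$ as origin, $Q+\bar Q=-P_0$ and $P=2Q+P_0$. Taking $P'=Q+\frac12P_0$ in the cocycle for $f$ shows that $\eta=\partial_2(P_0)$.
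\end{proof}

\section{Counting pencils}\label{sec:pencils}

A \emph{pencil} is an expression $u(x,y)=xu_1+yu_2$ in $W$ or $W'$. Write $F=\Det u=\sum F_ix^{3-i}y^i$. The pencil is \emph{regular} if $F\ne0$ and the entries of $u^\#$ have no common zero. In $W$, we count only pencils that satisfy the analogue of Definition \ref{d:adm}(2) and (3), with the normalized $n_1\wedge n_2$ in place of $b(M)$. This holds for the first two vectors of a reduced basis of $\Lambda$.

\begin{proposition}\label{p:pencil}
Let $Y^{-C}\le s_1\le s_2\le Y^C$ and $X_i=Ss_1^{3-i}s_2^i$. Let $\mathcal P(h)$ be the number of regular pencils in $L_h$, or in $L'_h$, with $\|u_i\|\ll s_i$. Set $\mathcal P(h)=0$ if the lattice has a nonzero vector shorter than $Y^{-C}$. Then
\[
\sum_{0<|\alpha|\ll S^2}\int_{[H]}\mathcal P(h)\,dh\ll Y^{o(1)}S^2(s_1s_2)^9\prod_{i=0}^2\max(1,1/X_i).
\]
If we count only pencils with $F_0=0$, the factor for $i=0$ may be replaced by $1/X_0$.
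\end{proposition}

\subsection{Local densities}
Fix a place $v$ and $\alpha\in\Q_v$ with $0<|\alpha|\ll1$. Let $D_v(F)$ be the measure, for $|du/dF|$, of the regular pencils in the unit ball that have form $F$. Let $\langle t\rangle$ be the largest element of $|\Q_v^\times|$ that is at most $t^{-1/2}$. Put $\ell(t)=2+|\log_pt|$, using the natural logarithm at $\infty$.

\begin{lemma}\label{l:local}
We have $D_v(F)\ll|\alpha|^{-1}\langle\|F\|\rangle\,\ell(|\alpha|\|F\|)^C$. If $v=p\notin\Sigma$ and $F$ is primitive, then the pencils with regular reduction contribute $O(1)$, and the others contribute $\ll p^{-1}|\alpha|^{-1}\ell(|\alpha|)^C$.
\end{lemma}
\begin{proof}
Two coprime binary quadratics generate all binary cubics. So $u\mapsto F$ is smooth at pencils with regular reduction, which gives the bound $O(1)$.

First consider $W'$. Write
\[
u=\begin{pmatrix}u'&c\\c^*&m\end{pmatrix},\quad u'=\begin{pmatrix}l&z\\\bar z&l'\end{pmatrix},\quad q=\det u',\quad F=mq-c^*u'^\#c .
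\]
We use the Gelfand--Tsetlin coordinates $(l,q,F)$. The values of a Hermitian form $B+\delta N$ at $e_i$, $e_i+e_j$, and $e_i+\delta e_j$ determine $2B$ and $2\alpha N$. Apply this to $u^\#$, using $uu^\#=F$, and then to $u'$. After one of boundedly many integral changes of coordinates, we may thus assume that
\[
\|l\|\gg\|q\|\asymp|q(1,0)|\gg\|F\|.
\]
The pencils with $\disc q\cdot\Res(F,q)=0$ have measure zero in the fiber.

\emph{The density of $q$.} Given $l$, integrating out $l'$ gives a factor $\|l\|^{-2}$. What remains is the equation $\Nm z(x_l)=-q(x_l)$, where $x_l$ is a unit root of $l$. The form $z_1^2-\alpha z_2^2$ has density $\ll\langle|t|\rangle$ at $t$, as one sees by solving for the variable in the larger term. The set of unit vectors with $|q(x)|\le t\|q\|$ has measure $\ll t^{1/2}$, rounded down into $|\Q_v^\times|$. Its measure is also $\ll t\|q\||\disc q|^{-1/2}$. Integrating over $l$, we find that $q$ has density $\ll\langle\|q\|\rangle\,\ell(|\disc q|)^2$.

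\emph{The density of $F$ given $u'=xP_1+yP_2$.} Integrating out $m$ gives a factor $\|q\|^{-2}$ and leaves the congruence $F\equiv-c^*u'^\#c\pmod q$. This is unchanged if we add to $c$ an element of $u'K_v^2$. After integrating out the $x$-coefficient of $c$, we may therefore take $c=yc_0$ with $\|c_0\|\ll1/\|q\|$. The congruence now prescribes $c_0^*P_i^\#c_0$ for $i=1,2$.

Diagonalizing both forms over $\overline\Q_v$ turns these equations into $z_i\bar z_i=\text{constant}$. The solutions form a torsor under a two-dimensional torus, with measure
\[
|4\alpha|^{-1}|\disc q|^{-1/2}\,|d\log z_1\wedge d\log z_2| .
\]
For the last factor, the maximal compact subgroup has measure $O(1)$. Our region meets $\ll\ell(|\alpha\disc q\Res(F,q)|)^2$ of its orbits. Altogether,
\[
D_v(F)\ll|\alpha|^{-1}\langle\|F\|\rangle\int_{\|F\|\ll\|q\|\ll1}\|q\|^{-2}|\disc q|^{-1/2}\,\ell(|\alpha\disc q\Res(F,q)|)^4\,dq .
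\]
Each shell $\|q\|\asymp t$ contributes $\ll\ell(|\alpha|\|F\|)^4$, which proves the first bound.

If $F$ is primitive and the reduction is irregular, then $q$ is primitive and shares a root with $F$ modulo $p$. There are $O(p^2)$ such classes of $q$, of which $O(p)$ have $p\mid\disc q$. Apart from logarithms, the integral is then $\ll p^{-1}+p^{-2}p^{1/2}$.

Now consider $W$. If $|\alpha|\gg1$ (or $p\nmid\alpha$ for $p\notin\Sigma$), multiplication by $\delta$ reduces us to $W'$. If $\alpha$ is small and $n_1\wedge n_2$ is not, then $B\mapsto F$ is uniformly submersive, and $D_v(F)\ll1$. There remains the case $p\,\|\,\alpha$ with $p\notin\Sigma$. The pencils with $p\mid n$ lie in $\delta W'$, and contribute $p^{-2}$ times the density of $F/\alpha$ for $W'$.

For the others, we may assume that the entry $n_3$ in the upper block is nonzero modulo $p$, and choose coordinates with $n_3=x$. Then $q=x^2+\alpha\det(xB_1+yB_2)$. Apply the second step to the Hermitian pencil $u'^\#/\delta$, whose determinant is $q/\alpha$. It gives a conditional density $\ll|\disc q|^{-1/2}\ell(\cdot)^2$. Now $\disc q/\alpha\equiv-4\det B_2$ modulo $p$ is a nondegenerate ternary form, so $\disc q/\alpha$ has bounded density by the Morse lemma. Hence these pencils contribute $\ll p^{1/2}\ell(\|F\|)^2$. If $F$ is primitive and the reduction is irregular, then $n_3$ divides $F$ modulo $p$, which has probability $O(1/p)$.
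\end{proof}

\subsection{Proof of Proposition \ref{p:pencil}}
Fix $\alpha$ and an integral form $F\ne0$ with $F_i\ll X_i$. The regular pencils with form $F$ are a homogeneous space under $H$. The stabilizer $T$ is a form of $(\overline\Q[x]/F)^\times/\mathbb G_m$, so it is connected and commutative of dimension two. Let $L(s,T)$ be the $L$-function of its maximal torus.

Unfold the integral. Each adelic orbit contains $O(1)$ rational orbits, and $\tau(T)\ll1$. The leading coefficient of $L(s,T)$ at $1$ is $\ll Y^{o(1)}$, since $L(s,T)$ is a product of Hecke $L$-functions of conductor $\ll Y^C$.

The volume of $[T]$ may be infinite, but our cutoff makes it finite. Indeed, in a reduced basis of the lattice, $\operatorname{Lie}T$ is defined by linear equations with coefficients $\ll Y^C$. So the rational primary subspaces of $T$ have covolumes between $Y^{-C}$ and $Y^C$. This confines $\log|\psi(t)|$ to an interval of length $O(\log Y)$, for each $\psi$ in a basis of the rational characters of $T$. The contribution of $F$ is therefore at most $Y^{o(1)}$ times the adelic measure of the relevant pencils, taken with convergence factors $L_p(1,T)^{-1}$.

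Call $p$ bad if it lies in $\Sigma$, divides $\alpha$, or changes the multiplicities of the roots of $F$ (including the case $p\mid F$). The product of the bad primes is $\ll Y^C$. At a good prime, Lang's theorem shows that the pencils with regular reduction have measure
\[
|H(\mathbb F_p)|\big/p^{14}|T(\mathbb F_p)|\le L_p(1,T),
\]
and the others have measure $O(1/p)$. The primes at which a given pencil is irregular divide a nonzero resultant of size $\ll Y^C$. So the good primes together contribute $\ll\sum_{n\le Y^C}C^{\omega(n)}/n=Y^{o(1)}$.

Let $c(F)$ be the content of $F$, and let $d(F)^2$ be the largest square dividing it. By Lemma \ref{l:local}, the bad primes contribute
\[
\ll Y^{o(1)}\,d(F)\,|\alpha|\,\frac{\gcd(\operatorname{rad}\alpha,c(F))}{\operatorname{rad}\alpha}.
\]
At $\infty$, we rescale to the unit ball, with parameter $\alpha/S^2$ and form $\tilde F=(F_i/X_i)$. This gives
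\[
\ll Y^{o(1)}(s_1s_2)^9(X_0X_1X_2X_3)^{-1}S^2|\alpha|^{-1}\|\tilde F\|^{-1/2}.
\]
Rankin's trick gives $\sum_{|\alpha|\ll S^2}\gcd(\operatorname{rad}\alpha,c(F))/\operatorname{rad}\alpha\ll Y^{o(1)}$. Finally, the number of $F\ne0$ with $d^2\mid F$ and $\|\tilde F\|\le t$ is $\ll td^{-2}X_3\prod_{i<3}\max(1,X_i)$. The factor for $i=0$ is absent if $F_0=0$. Summing over $d$ and over dyadic $t$ proves the proposition. \qed

\section{Counting cubes}\label{sec:count}

Let $\Omega=\Omega_\infty H(\hat\Z)$, where $\Omega_\infty$ consists of the $\exp(Z_1+\delta Z_2)$ with $Z_i$ traceless and $|Z_1|,S|Z_2|$ small. It has measure $\gg S^{-8}$ and distorts norms by a bounded factor. Stabilizers of cubes are bounded. So the number of orbits of admissible cubes with given $S$ and $\alpha$, and with any property stable under bounded distortion, is
\begin{equation}\label{eq:unfold}
\ll S^8\int_{[H]}\#\{\Lambda\subset L_h\text{ with that property}\}\,dh .
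\end{equation}
With logarithms to base $Y$, put
\[
\rho=\log R,\quad d_i=\log(r_3/r_i),\quad D=d_1+d_2,\quad y_k=\log(r_3\e_k),\quad A=\sum_k(-y_k)^+ .
\]
We suppress errors $o(1)$ in these quantities. Thus $\rho\ge0$, $\log r_3=(D+\rho)/3$, and $\sum y_k=2D+3\rho$. Fix a small constant $\kappa>0$. A cube is \emph{shallow} if $\max(A,d_1,\rho)\le\kappa$, and \emph{deep} otherwise.

\subsection{Deep cubes}
Call a cube \emph{flat} if $u_1,u_2,u_3$ have a common kernel on one side and $\e_1\e_2\e_3\le Y^{-\kappa/10}$. If $K$ is a field, then a common kernel on one side gives one on the other. So by Lemma \ref{l:geom}(2), flat cubes are of type $2$.

\begin{theorem}\label{t:deep}
The number of orbits of deep admissible cubes that are not flat and not of type $3$ or $6$ is $\ll Y^{10-\kappa/200}$.
\end{theorem}
\begin{proof}
Suppose that $u_1$ has rank $2$ and that $u_1,u_2,u_3$ have no common kernel. Then $u'u_1^\#u'$ has rank one for some $u'\in\{u_2,u_3,u_2+u_3\}$. By \eqref{eq:jordan} and \eqref{eq:NR},
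\begin{equation}\label{eq:rank2}
S\e_1^2\e_3^2r_3\gg1 .
\end{equation}
In every other case we have $S\e_1^3\gg1$, or \eqref{eq:NR} applies to $u_1$, or $\e_1\e_2\e_3>Y^{-\kappa/10}$. Also $Sr_1^3\gg1$. It follows that all $r_i$ and $\e_k$ lie between $Y^{-C}$ and $Y^C$. We may therefore fix $S$ and their dyadic sizes, and apply Proposition \ref{p:pencil}. We will bound \eqref{eq:unfold}, summed over $\alpha$, by $Y^{10+e+o(1)}$ for several exponents $e$.

Put $m(y)=\min(y^+,d_1)+\min(y^+,d_2)$. If $L_h$ contains one $\Lambda$ of the given shape, then it has $\ll\prod_i\max(1,r/r_i)\prod_k\max(1,r\e_k)$ vectors of length $\ll r$. Each such $\Lambda$ has $\gg(r_3/r_1)^2$ bases with lengths $\ll r_i$. So the logarithm of the number of such $\Lambda$ in $L_h$ is at most
\begin{equation}\label{eq:perlattice}
\sum_k\bigl(3y_k^+-m(y_k)\bigr)=3A+6D+9\rho-\sum_km(y_k).
\end{equation}

\emph{Step 1: pencils in $\Lambda$.} Each $\Lambda$ contains $\gg r_2/r_1$ pencils $(v_1,v_2+nv_1)$ of size $(r_1,r_2)$. They are regular, and $X_0\gg1$. Each lies in $\ll\prod_k\max(1,r_3\e_k)$ of the lattices $\Lambda$. Proposition \ref{p:pencil} gives
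\[
e=A-2d_1-\rho .
\]
Put $\kappa'=\kappa/100$. We are done unless $A\ge2d_1+\rho-\kappa'$, which we now assume. Then $A\ge\kappa-\kappa'$. Since $y_6\ge0$, we have $y_1\le-A/5\le-\kappa/6$. By \eqref{eq:NR}, the vector $u_1$ has rank at least $2$.

\emph{Step 2: one vector in $\Lambda^\perp$.} A general vector forms a regular pencil with $u_1$. Take $s_1=\e_1$, and let $s_2$ be a large power of $Y$. Proposition \ref{p:pencil} shows that our lattices have total measure $\ll Y^{o(1)}S^2\e_1^6\max(\e_1^3,1/S)$. Combining this with \eqref{eq:perlattice} gives
\[
e\le6y_1+3A+4D-\sum m(y_k)+\max(3y_1,-1)\le6y_1+3A+4D-\sum m(y_k)-\kappa/2 .
\]
If $y_2\ge0$, then $A=-y_1$. Also $\sum m(y_k)\ge D$, because $m$ is subadditive and $\sum y_k^+\ge d_1$. So $e\le3(D-A)-\kappa/2\le-\kappa/4$. If $y_3\ge(d_1-\kappa/20)^+$, then $6y_1+3A\le0$ and $m(y_k)\ge D-\kappa/10$ for $k\ge3$. So $e\le-\kappa/10$. We may thus assume that
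\[
y_2<0,\qquad y_3<(d_1-\kappa/20)^+ .
\]
In particular $\e_1\e_2\e_3\le Y^{y_1}$. Since the cube is not flat, $u_1,u_2,u_3$ have no common kernel.

\emph{Step 3: pencils in $\Lambda^\perp$.} Let $q=3$ if $u_1$ has rank $3$, and $q=4$ if it has rank $2$. By Lemma \ref{l:geom}, the pencil $(u_1,u)$ is regular for all $u\in\langle u_1,\dots,u_q\rangle$ off a hypersurface of bounded degree. So there are $\gg\prod_{k<q}(\e_q/\e_k)$ such $u$ of length $\ll\e_q$ outside $\langle u_1,\dots,u_{q-1}\rangle$. To count the $\Lambda$ orthogonal to a given pencil, we work in $u^\perp$. This deletes the term $k=q$ from the left side of \eqref{eq:perlattice}. Writing $Y^\beta$ for the product over $i$ in Proposition \ref{p:pencil}, we obtain
\[
e=10y_1+\sum_{1<k<q}y_k+(10-q)y_q-3y_q^++3A-\sum_{k\ne q}m(y_k)-7\rho+\beta .
\]

Suppose that $u_1$ has rank $3$. Then $X_0\gg1$ and $\beta=0$. If $y_3\le0$, then $A\le-y_1-y_2-3y_3$, so $e\le3y_1$. If $y_3>0$, then $A=-y_1-y_2$, so
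\[
e\le7y_1-2y_2+4y_3\le-\tfrac52A+4d_1\le-\tfrac12A+2\kappa' .
\]

Suppose that $u_1$ has rank $2$, so that $F_0=0$. By \eqref{eq:rank2}, we have $\log X_0\ge y_1-2y_3$, $\log X_1\ge-y_3$, and $\log X_2\ge0$. Hence $\beta\le2y_3-y_1+y_3^+$. If $y_4\le0$, then $A\le-y_1-y_2-y_3-2y_4$, so $e\le6y_1-2y_2\le4y_1$. If $y_4>0$, then
\[
e\le6y_1-2y_2+3y_3^++\bigl(3y_4-2m(y_4)\bigr)-7\rho .
\]
The function $3y-2m(y)$ is convex on $y\ge0$. We have $y_4\le\bar y:=(A+2D+3\rho-y_3^+)/3$, and $\bar y\ge d_1-\kappa'/3$. Evaluating at $0$ and at $\bar y$ bounds the bracket by $A+3\rho-y_3^++2\kappa'$. Thus
\[
e\le6y_1-2y_2+A+2y_3^++2\kappa' .
\]
If $y_3\le0$, then $A\le-y_1-2y_2$, so $e\le y_1+2\kappa'$. If $y_3>0$, then $6y_1-2y_2\le-2A$, so $e\le2(y_3-d_1)+3\kappa'\le-7\kappa'$. In every case $e\le-\kappa'$.
\end{proof}

\subsection{Shallow cubes}
We use the following case of \cite[Theorem 1.5]{EMMV}. Let $\tilde H$ be a simply connected semisimple $\Q$-group that maps with finite kernel onto a geometrically maximal connected subgroup of $\SL_9$. Then the average of $\psi\in C_c^\infty([\SL_9])$ over any translate of $[\tilde H]$ differs from $\int\psi$ by $O(\mathrm{vol}^{-\kappa_0}\mathcal S(\psi))$. Here $\mathcal S$ is an adelic Sobolev norm, $\mathrm{vol}^{-1}$ is the measure of the part of the acting group in a fixed neighborhood of $1$, and the constants are absolute.

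\begin{proposition}\label{p:bulk}
Let $\kappa$ be small, and let $\alpha$ be a nonsquare. Let $\phi=\prod\phi_v\ge0$ be a smooth compactly supported function on $W^3(\A)$, with $\phi_p$ the indicator of $W^3(\Z_p)$ outside a fixed finite set. Suppose that its support, level, and derivatives are bounded, after rescaling by $R^{1/3}$ at $\infty$. Then
\[
\int_{[G]}\ \sum_{M\text{ shallow}}\phi(g^{-1}M)\,dg\le3\int\phi+O(Y^{-\kappa}).
\]
\end{proposition}
\begin{proof}
Take $\tilde H=\Res_K\SL_3$. Its image $\SL_3\otimes\SL_3$ is maximal in $\SL_9$. The embedding $\mathfrak{sl}_3(O)\to\operatorname{End}W(\Z)$ is primitive up to bounded index, as one checks modulo $\alpha$ at the primes dividing $\alpha$. So the integral gauge form is bounded by coordinate forms on $\operatorname{End}W$. By B\'ezout's theorem, each of these has integral $O(1)$ over the part of $\tilde H$ in a unit ball. The same holds at $\infty$ with a factor $S^{-8}$. At $p\nmid6\alpha$, the stabilizer of the lattice is hyperspecial. Thus $\mathrm{vol}\gg S^{8-o(1)}$, and this is unchanged by translation by $H(\A)$.

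Since $\tilde H$ maps to a normal subgroup of $G$, the integral over $[G]$ is $\tau(G)=3$ times an average of averages over translates of $[\tilde H]$. For a shallow cube, the minima of $\Lambda$ and $L_h$ are $Y^{O(\kappa)}$. Using \eqref{eq:approx}, we may therefore bound the integrand by the sum over all independent triples, multiplied by a smooth cutoff. This function has Sobolev norm $Y^{O(\kappa)}$. By the Siegel--Rogers mean value formula, its integral over $[\SL_9]$ is at most $\int\phi$. Since $S\ge Y^{1-\kappa}$, the result follows.
\end{proof}

Take $\phi$ to majorize the region of Definition \ref{d:adm}, so that $\int\phi\ll R^9$. With Theorem \ref{t:deep}, this gives
\begin{equation}\label{eq:crude}
\#\{\text{orbits of nonexceptional admissible cubes with parameter }S\}\ll Y^9S+Y^{10-\kappa/200}.
\end{equation}

\section{Exceptional cubes}\label{sec:exc}

Put $\nu(E)=\log(CY^{12}/|\Delta|)\prod_{p^2\mid\Delta}2v_p(\Delta)$. Let $\cD_n(E)\subset\Sel_n(E)$ be the set of classes arising from cubes of type $n$.

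\subsection{Boundedness of the average}

\begin{lemma}\label{l:pack}
For every $\epsilon>0$, we have $|\cD_n(E)|\le\epsilon|\Sel_n(E)|+O_\epsilon(\nu(E)^{60})$.
\end{lemma}
\begin{proof}
Write $E(\mathbb C)=\mathbb C^\times/q^\Z$ with $1/|q|\asymp Y^{12}/|\Delta|$. Partition $E(\Q)$ according to the components of the N\'eron model, and according to unit intervals for the logarithm of the modulus in $\mathbb C^\times/q^\Z$. There are $O(\nu(E))$ parts. The formulas for local heights \cite[Chapter VI]{Si} show that distinct points in one part have difference of height at least $\frac1{12}\log|\Delta/q|-O(1)=\log Y-O(1)$.

A spherical code in dimension $r$ with angle $\varphi\le60^\circ$ has size at most $(\sin\frac\varphi2)^{-r}2^{-(0.599+o(1))r}$ \cite{KL}. Let $r$ be the rank of $E$. Lifting a ball to a sphere in one more dimension, Lemma \ref{l:small} gives
\[
|\cD_n|\ll\nu(E)(1.33\sqrt{\theta_n})^r\le\nu(E)\,n^{59r/60}\le\nu(E)|\Sel_n|^{59/60}.\qedhere
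\]
\end{proof}

\begin{lemma}\label{l:forms}
\begin{enumerate}
\item There are $\ll Y^9/S$ translation classes of $S$-reduced quartics with a given leading coefficient.
\item Consider classes of smooth integral ternary cubics with no rational flex, of size $\ll Y$ in some unimodular metric on $\Z^3$. Those whose largest and smallest minima have ratio at least $\sigma$ number $\ll Y^{10}\sigma^{-1/3}$. Those that vanish at a shortest vector number $o(Y^{10})$.
\item For every $C$, we have $\sum_E\nu(E)^C(|\Sel_2|+|\Sel_3|)\ll Y^{10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
These are variants of counts in \cite{BS2,BS3,AH}. In (1), the box has $\ll Y^{10}/S^2$ points, and each class has $\gg Y/S$ representatives in it.

In (2), let $t_1\le t_2\le t_3$ be the minima. The cubics lie in a box with sides $Yt_it_jt_k$, and each class has $\gg(t_3/t_1)^2$ representatives in it. The sides for $x^2z$ and $xy^2$ are $\gg1$, since otherwise there is a rational flex or a singular point. So the box has $\ll Y^{10}(t_3/t_1)^{3/2}$ points, which gives the first claim. When $t_3/t_1\le Y^{1/10}$, all sides exceed $Y^{1/2}$, which gives the second.

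For (3), Selmer classes have integral models \cite{CFS}, and $\nu(E)=Y^{o(1)}$. By (1) and (2), we need only consider boxes whose sides exceed $Y^{1/2}$. For the trivial class we use the box of $(I,J)$. Grouping the prime powers in $\Delta$ shows that
\[
\prod_{p^2\mid\Delta}(2v_p(\Delta))^C\ll\sum\sigma_0(q)^{C'},
\]
where $\sigma_0$ is the divisor function and $q\le Y^{1/10}$ runs over the squareful divisors of $\Delta$. For $i\ge2$, the condition $p^i\mid\Delta$ has density $\ll\min(p^{-2},p^{-i/12})$, so the resulting Euler product converges. The logarithmic factor may be truncated at $|\Delta|=Y^{12-1/10}$ at the cost of a constant. It then varies by $O(1)$ on subboxes of relative size $Y^{-1/10}$, and its powers are integrable.
\end{proof}

By Proposition \ref{p:param} and Lemma \ref{l:pack} with $\epsilon$ small,
\begin{equation}\label{eq:split}
|\Sel_6(E)|\ll\nu(E)^{60}(|\Sel_2|+|\Sel_3|)+\#\{(\eta,\xi)\text{ with a nonexceptional admissible cube}\}.
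\end{equation}
Lemma \ref{l:forms}(3) and \eqref{eq:crude} now show that the average is finite:
\begin{equation}\label{eq:bounded}
\sum_E|\Sel_6(E)|\ll Y^{10}.
\end{equation}

\subsection{Exceptional cubes are negligible}

\begin{proposition}\label{p:exc}
The number of $(E,\eta,\xi)$ with $\xi\ne0$ that have an exceptional admissible cube is $o(Y^{10})$.
\end{proposition}
\begin{proof}
Let $\cT_n$ be the set of curves that have such a cube of type $n$. By Lemma \ref{l:pack}, Lemma \ref{l:forms}(3), \eqref{eq:bounded}, and the Cauchy--Schwarz inequality, it suffices to show that
\[
\sum_{\cT_3}|\Sel_2|,\qquad\sum_{\cT_2}|\Sel_3'|,\qquad|\cT_6|
\]
are all $o(Y^{10})$.

\emph{Type $3$.} We have $|\cT_3|=o(Y^{10})$ by Lemma \ref{l:forms}(2), and $\sum|\Sel_2|^2\ll Y^{10}$ by \cite{BSS}.

\emph{Type $2$.} Lemma \ref{l:forms}(1) gives $|\cT_2|\ll Y^9\log Y$. For each $E\in\cT_2$, fix one reduced $f$ with $\alpha=s^2$, and consider the cubes of Proposition \ref{p:param}. Those that are also of type $3$ or $6$ are negligible by Lemma \ref{l:pack} and \eqref{eq:bounded}. The shallow ones number $\ll Y^{9+O(\kappa)}$ by \eqref{eq:unfold}, since there are only $O(S)$ square values of $\alpha$. By Theorem \ref{t:deep}, only the flat cubes remain.

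Use the projection $\delta\mapsto s$. The element $h$ gives a unimodular lattice $\Lambda'$ of row vectors that multiply $L_h$, and its dual multiplies $L'_h$. Suppose, by symmetry, that $wu_i=0$ for $i\le3$. The cubic form
\[
l\mapsto\det(lu_1,lu_2,lu_3)/s
\]
on the dual of $\Lambda'$ is nonzero, since otherwise the plane $\langle u_1,u_2,u_3\rangle$ would meet $\Gamma$ in infinitely many points. In each local frame $u_iw^T=2sN_iw^T$. So this form is integral and has size $\ll\e_1\e_2\e_3\le Y^{-\kappa/10}$. The minima of $\Lambda'$ therefore have ratio $\gg Y^{\kappa/30}$.

Similarly $lM_il^T=s\,lB_il^T$, so $g'(l)=\det(lM_1,lM_2,lM_3)/s$ is an integral cubic on $\Lambda'$ of size $\ll Y$. It is the curve $g_M=0$ embedded by $\cA\pm P$. So it determines $E$, and it determines $\xi$ up to $O(1)$ choices. By Lemma \ref{l:forms}(2), there are $o(Y^{10})$ possibilities in which $g'$ has no rational flex. There are $O(|\cT_2|)$ others.

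\emph{Type $6$.} We may discard a set of curves of arbitrarily small density. By Lemma \ref{l:forms} and the geometric and squarefree sieves \cite{BS2}, we may then assume that $S\asymp Y$, $|\alpha|\asymp Y^2$, $|\Delta|\asymp Y^{12}$, and $r_i\asymp1$, and that $\alpha\Delta$ has bounded square part. The asymptotic count in \cite{BS5} equals the volume of the fundamental domain, so little of it lies high in the cusp. We may therefore also assume that every nonzero class in $\Sel_5(E)$ has an integral model with invariants a fixed rescaling of $(I,J)$ and with entries $\ll Y^{1/5}$.

Let $u$ be the primitive short vector of rank one. In the notation of Lemma \ref{l:small}, the hyperplane class of $\Gamma$ is $2\cA+3P$, and $6Q-2\cA-3P=-P_0$. So projection from $u$ gives a quintic curve in $\PP(\Lambda^\perp/u)$ with class $\partial_5(\pm P_0)$. This class is nonzero. Indeed $P_0\ne0$ and $\hat h(P_0)\le19\log Y+O(1)$, while the local height formulas now give $\hat h\ge\log Y-O(1)$ for all nonzero points.

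We claim that $\Lambda^\perp/u$ agrees with the lattice $\Z^5$ of the integral model, up to scaling and bounded distortion. At $\infty$, and at the bounded set of primes with $p\le5$ or $p^2\mid\alpha\Delta$, this holds because both curves vary in compact families of smooth curves. At any other prime, the closure of $\Gamma$ is the minimal regular model, embedded by a complete linear system. If $p\nmid\alpha$, it is a complete intersection in $\PP^2\times\PP^2$ that projects isomorphically onto a plane cubic with $v_p(\disc)\le1$. If $p\mid\alpha$, the equations $B_u^\#=0$ and $B_un_u=0$, together with orthogonality, identify its reduction with the Veronese image of the smooth cubic $g_M$. In both cases the two lattices are dual to the sections of the same degree $5$ line bundle on the minimal model. This proves the claim.

Thus $\e_1\asymp\|u\|$ and $\e_2\asymp\e_6\gg1$. By \eqref{eq:perlattice}, each $L_h$ contains $\ll\e_1^{-3}$ of these cubes. Also $\e_1\gg Y^{-2}$ by \eqref{eq:line}. We now unfold as in Section \ref{sec:pencils}, on the cone of rank one matrices. If $(m,c^*)$ is the first row, the invariant measure is $dm\,dc/m^2$. The finite places contribute $\ll C^{\omega(\alpha)}L(1,\chi)$, and the ball of radius $\e_1$ has measure $\ll\e_1^3/S$. By \eqref{eq:unfold}, the total count is $\ll Y^{9+o(1)}$.
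\end{proof}

\section{Selmer groups from Hermitian cubes}\label{sec:main}

We now prove the main theorem. By \cite{BS2,BS3}, the pairs $(\eta,\xi)$ with $\eta=0$ or $\xi=0$ contribute $4+3-1=6$ to the average. We must show that the other pairs contribute at most $6$.

\subsection{Negligible sets}

\begin{lemma}\label{l:tails}
The limit superior of the contribution of each of the following to the average tends to $0$ as $Z\to\infty$:
\begin{enumerate}
\item pairs for which $\eta$ has an $S$-reduced representative with $S\le Y/Z$;
\item curves with $|\Delta|_p\le1/Z$ for a fixed $p$, or with $|\Delta|\le Y^{12}/Z$;
\item curves with $p^2\mid\Delta$ for some $p\in(Z,Z']$, uniformly in the fixed number $Z'$.
\end{enumerate}
Curves with a rational point of order $2$ or $3$ contribute $0$.
\end{lemma}
\begin{proof}
Part (1) follows from Propositions \ref{p:param} and \ref{p:exc}, Lemma \ref{l:forms}(1), and \eqref{eq:crude}.

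For (2) and (3), use \eqref{eq:split}. Its first term is negligible by Lemma \ref{l:forms}(3) and the Selmer averages in congruence families \cite{BS2,BS3}. For its second term, impose the condition on $\Delta$ in Proposition \ref{p:bulk}. The polynomial $\disc g_M$ is nonzero even for $\alpha=0$, so the volume in (2) tends to $0$ uniformly. For $\alpha\ne0$ it is the hyperdeterminant, which is irreducible \cite{GKZ}. So $p^2\mid\Delta$ has density $O(p^{-2})$ if $p\nmid\alpha$, and $O(1/p)$ if $p\mid\alpha$. Summing over $\alpha$ and $p$ gives $O(1/Z)$.

If $E$ has a rational point of order $n\in\{2,3\}$, then descent by isogeny gives $|\Sel_n|\le Y^{o(1)}$. For $n=2$, there are $O(Y^6)$ such curves, and $|\Sel_3|$ has bounded average over them \cite{BH2}. For $n=3$, there are $O(Y^4)$ such curves, and we apply the Cauchy--Schwarz inequality with \cite{BSS}.
\end{proof}

\subsection{The main term}
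Fix $\epsilon>0$, and let $\Sigma$ consist of $\infty$ and the primes up to a large $z$. By Lemma \ref{l:tails}(2), we can choose smooth functions $\Psi_v(I,J)\ge0$ for $v\in\Sigma$, compactly supported in $\{\Delta\ne0\}$, such that
\[
\prod_{v\in\Sigma}\int\Psi_v\le(1+\epsilon)|\cE(Y)|
\]
and $\prod\Psi_v(E)=1$ outside a set of curves contributing at most $\epsilon$. Here $\Psi_\infty$ is a fixed function of $(I/Y^4,J/Y^6)$. We also discard the curves with rational $2$- or $3$-torsion, so that all rational stabilizers are trivial.

For $v\in\Sigma$, choose a smooth function $\varphi_v\ge0$ on quartics, compactly supported in $\{a\neq0\}$. We require its $\PGL_2(\Q_v)$-orbital integral to be $\Psi_v(E_f)$ on soluble quartics and $0$ on the others. We take $\varphi_p$ invariant under $\operatorname{diag}(\Z_p^\times,1)$. The change of variables in \cite{BS2} has a constant rational Jacobian, and
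\begin{equation}\label{eq:localratio}
|E(\Q_v)/nE(\Q_v)|\big/|E(\Q_v)[n]|=|n|_v^{-1}.
\end{equation}
So $\prod_\Sigma\int\varphi_v=\prod_\Sigma\int\Psi_v$ by the product formula. For $p\notin\Sigma$, let $\varphi_p$ be the indicator of the integral quartics. Each class $\eta$ then satisfies
\[
\int_{[\PGL_2]}\ \sum_{f\in\eta}\varphi(\gamma^{-1}f)\,d\gamma\ge1-\epsilon ,
\]
and one integral model outside $\Sigma$ already accounts for this inequality.

By Lemma \ref{l:tails}(1), we may assume that this model has bounded height in the Siegel set. Its contribution to the integrand then lies in a fixed equicontinuous family of functions of $\gamma$ with fixed compact support. Long closed horocycles equidistribute on each congruence quotient, and $\tau(\PGL_2)=2$. So after translating $\varphi_\infty$ by a large fixed diagonal matrix, we have
\begin{equation}\label{eq:horo}
\sum_{\beta\subset\eta}\prod_v\Phi_v(\beta)\ge\frac{1-2\epsilon}2,\qquad \Phi_v(\beta)=\int_{\Q_v}\varphi_v\bigl(f(x+ty,y)\bigr)\,dt .
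\end{equation}
Here $\beta$ runs over the translation classes of rational quartics $f\in\eta$. After multiplication by a fixed square, the classes that occur have $S$-reduced representatives with $S\asymp Y$ and $|a|\asymp Y^2$, and $|a|_p\asymp1$ for $p\in\Sigma$.

We may assume that no $p\notin\Sigma$ has $p^2\mid a$ and $p\mid b$. Indeed, such a prime has $p^2\mid\Delta$, and it gives $\eta$ a representative with $S\ll Y/p$. Choose $Z'$ large. Then Lemma \ref{l:tails}(3) handles $p\le Z'$, and Lemma \ref{l:tails}(1) handles $p>Z'$.

It follows that $\Phi_p(\beta)\le1$ for $p\notin\Sigma$. For if a nonintegral $t$ preserved integrality, the coefficients of $x^2y^2$ and $xy^3$ would give $2at+b\equiv4at+3b\equiv0\pmod p$. This forces $p^2\mid a$ and $p\mid b$.

Now fix $a$. For $v\in\Sigma$, choose a smooth compactly supported $\phi_v\ge0$ on $W^3(\Q_v)$ whose $G(\Q_v)$-orbital integral is $\Phi_v(\beta)$ at each soluble $M_{\beta,\xi}$, and $0$ elsewhere. After the scaling \eqref{eq:scale}, the data $(\alpha,\beta)$ range over compact sets on which $\alpha\Delta\neq0$. So we can make these choices uniformly, apart from a factor $S^8$ in $\phi_\infty$. For $p\notin\Sigma$, let $\phi_p$ be the indicator of $W^3(\Z_p)$. The quotient of $db\,dc\,dd\,de$ by $dt$ is $\alpha\,dc\,dd\,de$. Hence Lemma \ref{l:orbits}(3) and \eqref{eq:localratio} give
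\[
\int\phi_v=|j/3|_v\int\varphi_v(a,b,c,d,e)\,db\,dc\,dd\,de\qquad(v\in\Sigma).
\]

By Proposition \ref{p:int}, each $M_{\beta,\xi}$ has an integral model at every $p\notin\Sigma$. A fixed multiple of it is therefore admissible. The exceptional and the deep cubes contribute $o(Y^{10})$, by Proposition \ref{p:exc} and Theorem \ref{t:deep}. Each remaining cube contributes at least $(1-\epsilon)\prod_\Sigma\Phi_v(\beta)$ to the integral in Proposition \ref{p:bulk}. We sum that proposition over $a$, noting that the sum of its main terms is a Riemann sum. This gives
\[
(1-\epsilon)\sum_{\beta,\ \xi\ne0}\ \prod_{v\in\Sigma}\Phi_v(\beta)\le3\prod_{v\in\Sigma}\int\varphi_v+o(Y^{10})\le\bigl(3+3\epsilon+o(1)\bigr)|\cE(Y)| .
\]
By \eqref{eq:horo}, the pairs with $\eta,\xi\ne0$ contribute at most $6+O(\epsilon)$ to the average over $\cE(Y)$. Letting $\epsilon\to0$ and summing over dyadic $Y$ proves the theorem. \qed

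\medskip
Our count treats every integral cube at a large prime as though it were a distinct Selmer element. For $p^2\mid\Delta$ this may be an overcount, and it is the main obstacle to a lower bound. We therefore ask:

\begin{question}
Does the contribution of the cubes with $p^2\mid\Delta$ for some prime $p>Z$ tend to $0$ as $Z\to\infty$? Can other Hermitian representations with a varying algebra be used to bound further Selmer moments?
\end{question}

\end{document}
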